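# Almost all cubic edge-transitive graphs are semisymmetric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, among connected cubic edge-transitive graphs with at most $X$ vertices, the proportion that are vertex-transitive tends to $0$. The proof rests on new upper and lower bounds for normal subgroup growth. For free groups these bounds match, and show that there are $X^{((d-1)/2+o(1))\log_2X}$ finite $d$-generator groups of order at most $X$.

## 1. Introduction

Graphs are finite, simple and connected, and are counted up to isomorphism. Logarithms are to base 2.

A cubic edge-transitive graph is either arc-transitive or *semisymmetric* (not vertex-transitive). Semisymmetric graphs are often built one family at a time. For example, Malnič, Marušič, Miklavič and Potočnik [MMMP] construct covers of the Möbius–Kantor graph along which no vertex-transitive group lifts, and note that the covering graph may still acquire extra automorphisms. We ask which of the two kinds of graph is typical.

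Let $\mathrm{AT}(X)$ and $\mathrm{SS}(X)$ count the cubic arc-transitive and semisymmetric graphs with at most $X$ vertices. The data favour the first kind: $\mathrm{AT}(10^4)=3815$ and $\mathrm{SS}(10^4)=1043$ [CP]. The best asymptotic result, due to Conder and Potočnik [CP] and extending [PSV], places both functions between $X^{a\log X}$ and $X^{b\log X}$ for some positive constants $a,b$. It does not compare them.

**Theorem A.** *As $X\to\infty$,*
$$X^{(1/12-o(1))\log X}\le \mathrm{AT}(X)\le X^{0.165\log X},\qquad X^{(1/6-o(1))\log X}\le \mathrm{SS}(X)\le X^{0.316\log X}.$$
*Hence $\mathrm{AT}(X)/\mathrm{SS}(X)\le X^{-(\log X)/1000}$ for large $X$, and almost all cubic edge-transitive graphs are semisymmetric.*

This requires control of the constant in normal subgroup growth, which was unknown even for free groups. Let $f_d(m)$ be the number of groups of order $m=\prod p^{v_p}$ that can be generated by $d$ elements. Mann [Ma] proved a lower bound of type $m^{c\log m}$ for powers of a prime. Lubotzky [Lu] proved $f_d(m)\le m^{2(d+1)(1+\sum v_p)}$, settling a conjecture of Mann and Pyber. For $p$-groups, Jaikin-Zapirain [JZ] proved
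$$p^{(d-1)v^2/4+o(v^2)}\le f_d(p^v)\le p^{(d-1)v^2/2+o(v^2)}.$$
We close these gaps.

**Theorem B.** *Fix $d\ge2$. As $m=\prod p^{v_p}\to\infty$,*
$$\log f_d(m)=\frac{d-1}{2}\sum_p v_p^2\log p+o(\log^2m).$$
*In particular, $f_d(p^v)=p^{(d-1)v^2/2+o(v^2)}$ for fixed $p$. The number of $d$-generator groups of order at most $X$, and the number of normal subgroups of index at most $X$ in the free group of rank $d$, are both $X^{((d-1)/2+o(1))\log X}$.*

Both theorems come from two general estimates.

**Theorem C.** *Let $F$ be a free normal subgroup of finite rank $r\ge2$ and finite index in $\Gamma$, and put $Q=\Gamma/F$. Suppose that some tensor power of $H_1(F,\mathbb F_p)$ contains the regular module $\mathbb F_pQ$. Then at least*
$$p^{\left(\frac{r-1}{2|Q|}-o(1)\right)n^2}$$
*normal subgroups of $\Gamma$ lie in $F$ with index dividing $p^n$.*

For the upper bound, let $\Gamma$ be finitely generated and let $\Lambda\le\Gamma$ have finite index. For finite $\mathbb F_p\Gamma$-modules $A,B$, put $W=\operatorname{Hom}(A,B)$ and
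$$\langle A,B\rangle_\Lambda=\log\frac{|H^1(\Lambda,W)|}{|H^0(\Lambda,W)|}=\log\frac{|Z^1(\Lambda,W)|}{|W|}.$$
We omit the subscript when $\Lambda=\Gamma$. Given a subgroup $\Delta$ of finite index, define
$$b_p(v)=\max\ \min_{\Lambda\in\{\Gamma,\Delta\}}\ \sum_{i<j}\langle A_i,A_j\rangle_\Lambda ,$$
where the maximum is over all sequences $(A_i)$ of simple $\mathbb F_p\Gamma$-modules of total dimension at most $v$.

**Theorem D.** *The group $\Gamma$ has at most $2^{\sum_p b_p(v_p)+o(\log^2m)}$ normal subgroups of index $m=\prod p^{v_p}$.*

Counting along a chief series, and finding normal subgroups inside an abelian section, are established methods [Ma, JZ, PSV, BSP]. Our lower bound uses many layers of a $p$-central series at once. Our upper bound removes the contribution of power and commutator relations for arbitrary chief factors. The modular group needs a further argument (Section 7).

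We do not determine the exact constants in Theorem A. We expect that the lower bounds are sharp.

## 2. Results used

**(F1)** By the classification of finite simple groups, every nonabelian finite simple group $T$ is 2-generated, there are at most two of each order, and $|H_2(T,\mathbb Z)|=|T|^{o(1)}$. Also $\dim H^2(T,B)\le17.5\dim B$ for every finite-dimensional module $B$ over a field [GKKL, Theorem B].

**(F2)** The *rank* of a finite group is the least $R$ such that all its subgroups are $R$-generated. For a finite $p$-group $P$, $\dim H^2(P,\mathbb F_p)$ is bounded in terms of $p$ and the rank of $P$ [LM]. A $p$-group of automorphisms of a finite abelian $p$-group of rank $R$ has rank bounded in terms of $R$ (P. Hall; see [Ro]).

**(F3)** Let $F$ be free of rank $r\ge2$, and let $I$ be the augmentation ideal of $\mathbb F_pF$. The Zassenhaus subgroups $Z_i=F\cap(1+I^i)$ satisfy $[Z_i,Z_j]\le Z_{i+j}$, $Z_i^p\le Z_{pi}$ and $\bigcap Z_i=1$. The quotients $L_i=Z_i/Z_{i+1}$ form the free restricted Lie algebra on $L_1=H_1(F,\mathbb F_p)$ [La]. By Witt's formula, $d_i=\dim L_i\sim r^i/i$, and the left-normed commutators span a subspace of codimension $o(d_i)$ in $L_i$.

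**(F4)** A cubic edge-transitive graph is a quotient of the cubic tree by a normal subgroup of one of 22 edge-transitive groups. Their vertex stabilisers have order $3\cdot2^k\le384$ [DM, Go]; see [CP]. Arc-transitive graphs come from seven of these groups, which are $s$-arc-regular with $1\le s\le5$:

- For $s=1$ the group is $C_2*C_3$.
- For $s=2$ it is $S_3*_{C_2}E$, with $|E|=4$.
- For $s=4$ it is $S_4*_{D_8}E$, with $|D_8|=8$ and $E$ dihedral or quasidihedral of order 16.
- The groups with $s=3$ and $s=5$ contain, with index 2, groups with $s=2$ and $s=4$ respectively.

We also use an elementary observation.

**(F5)** If $\Lambda\le\Gamma$ has fixed finite index, then $N\mapsto N\cap\Lambda$ is at most $X^{O(1)}$-to-one on normal subgroups of index at most $X$. Indeed, $N$ has bounded order modulo its intersection with the core of $\Lambda$.

## 3. Proof of Theorem C

Use the notation of (F3), and put $\Omega=\mathbb F_pQ$. Free $\Omega$-modules are injective. The dual of a finite free module is free, as is its tensor product with any module.

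Fix $h\ge2$, let $g$ be large, and put $P_0=(\mathbb F_p\Gamma)^g$.

**Step 1.** *There is a $\Gamma$-epimorphism $Z_i\to P_0/I^hP_0$ with $|F:Z_i|\le p^{Cg}$, where $C$ is independent of $g$ and $h$.*

Fix $k$ with $\Omega\subseteq L_1^{\otimes k}$, and take the least $i$ with $d_{i-k}\ge2g$. The index bound follows from (F3).

Put $\mathcal A=\mathbb F_pF/I^h$. For large $g$, the group $R=Z_i/Z_{i+h}$ is elementary abelian and is an $\mathcal A$-module. Since $\dim\mathcal A=1+r+\dots+r^{h-1}$, (F3) gives
$$\dim R/IR\sim d_i,\qquad \dim R\sim d_i\dim\mathcal A .$$
So a free cover $\mathcal A\otimes(R/IR)\to R$ has kernel of dimension $o(d_i)$.

A functional $\lambda$ on the quotient $L_i$ of $R/IR$ gives a map $1\otimes\lambda:\mathcal A\otimes(R/IR)\to\mathcal A$. Call $\lambda$ *liftable* if this map factors through $R$. This imposes $o(d_i)$ linear conditions on $\lambda$.

The commutator map $L_{i-k}\otimes L_1^{\otimes k}\to L_i$ is $Q$-equivariant, and its kernel and cokernel have dimension $o(d_i)$. Hence the liftable functionals map onto a subspace of codimension $o(d_i)$ in $(L_{i-k}\otimes L_1^{\otimes k})^*$. The latter module has a free submodule of rank $d_{i-k}$. Intersecting with the $\mathbb F_p$-span of a free basis, we find liftable $\lambda_1,\dots,\lambda_g$ whose $Q$-translates are linearly independent.

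They give an $F$-map $R\to\mathcal A^g$. Frobenius reciprocity turns it into a $\Gamma$-map $R\to\operatorname{Coind}_F^\Gamma\mathcal A^g\cong P_0/I^hP_0$. This map is onto modulo $I$, by independence of the translates, and is therefore onto.

**Step 2.** *At least $p^{|Q|(r-1)g^2h(h-1)/2}$ submodules of $P_0$ contain $I^hP_0$ and have codimension $|Q|gh$.*

We construct chains $P_0>P_1>\dots>P_h$ with $P_1=IP_0$ and all factors isomorphic to $\Omega^g$. Suppose $P_l$ has been chosen. Since $H_2(F,-)=0$, every submodule of $P_0$ has $H_1(F,-)=0$. So there is an exact sequence
$$0\to L_1\otimes\Omega^g\to P_l/IP_l\to P_{l-1}/IP_{l-1}\to\Omega^g\to0 .$$
Thus $IP_{l-1}/IP_l\cong\Omega^{rg}$, and by induction $P_l/IP_l\cong\Omega^{g+(r-1)gl}$.

Fix a copy of $\Omega^g$ in $IP_{l-1}/IP_l$, and let $P_{l+1}/IP_l$ be any complement to it in $P_l/IP_l$. The number of choices is
$$|\operatorname{Hom}_Q(\Omega^{(r-1)gl},\Omega^g)|=p^{|Q|(r-1)g^2l}.$$
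We have $P_l=IP_{l-1}+P_{l+1}$, and so $P_l=IP_{l-1}+P_h$ by downward induction. Hence $P_h$ determines the chain, and Step 2 follows.

Now take $g=\lfloor n/(|Q|h+C)\rfloor$ and pull the submodules back to $Z_i$. Letting first $n$ and then $h$ tend to infinity proves Theorem C. ∎

The subgroups constructed have index $p^{n-o(n)}$ in $F$, and they lie in $Z_i$ with $i\to\infty$.

## 4. Passing through one chief factor

Let $\Gamma$ be finitely generated. Let $A=K/K'$ be a chief factor of $\Gamma$, with $K'$ of finite index. Let $D$ be a $p$-primary $\Gamma$-module on which $K$ acts trivially, and suppose that $M=D[p]=\{x:px=0\}$ is finite. We write $\operatorname{Hom}_\Gamma(K,D)$ for the homomorphisms that are equivariant for conjugation on $K$.

Let $\mathcal E$ be the group, under Baer sum, of central extensions of $A$ by $D$ equipped with a compatible $\Gamma$-action. Each $\varphi\in\operatorname{Hom}_\Gamma(K',D)$ gives a pushout
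$$E_\varphi=(K\times D)/\{(k,-\varphi(k)):k\in K'\}\in\mathcal E .$$
This class is zero exactly when $\varphi$ extends equivariantly to $K$. So the cokernel $S$ of the restriction map $\operatorname{Hom}_\Gamma(K,D)\to\operatorname{Hom}_\Gamma(K',D)$ embeds in $\mathcal E$. An element of $K$ acts on $E_\varphi$ as conjugation by its image.

If $A$ is a $p$-group, put $W=\operatorname{Hom}(A,M)$. The kernel of restriction is then $H^0(\Gamma,W)$. The members of $\mathcal E$ that are abelian and split as abelian groups form the subgroup $H^1(\Gamma,W)$. If $A$ is not a $p$-group, restriction is injective.

**Lemma 1.**

1. *If $A$ is an abelian $p'$-group, then $S=0$.*
2. *If $A=T^r$ with $T$ nonabelian simple, then $|S|\le|H_2(T,\mathbb Z)|^{\dim M}$.*
3. *If $A$ is a $p$-group, then $|S|\le|H^1(\Gamma,W)|\,|M|^2$.*

*Proof.* In cases 1 and 2 we have $\operatorname{Hom}(A,D)=0$. A splitting is then unique, hence equivariant, so $S$ embeds in $H^2(A,D)^\Gamma$. In case 1 this group is zero. In case 2 it is $\operatorname{Hom}_\Gamma(H_2(T,\mathbb Z)^r,D)$, and $\Gamma$ permutes the $r$ factors transitively.

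Consider case 3. Put $\mathcal H=\operatorname{Hom}_\Gamma(K,W)$. It contains $\mathcal B=\operatorname{Hom}_\Gamma(A,W)$, the space of equivariant bilinear maps $A\times A\to M$. The commutator map of an extension, and the action of $K$ on it, define homomorphisms
$$\beta:\mathcal E\to\mathcal B,\qquad\rho:\mathcal E\to\mathcal H,$$
and $S\subseteq\ker(\rho-\beta)$.

Taking $p$-th powers maps $\ker\beta$ to $\operatorname{Hom}_\Gamma(A,D/pD)$ with kernel $H^1(\Gamma,W)$. As $A$ is a cyclic module and $|D/pD|\le|M|$, we get $|\ker\beta|\le|H^1(\Gamma,W)||M|$. It remains to prove
$$|\ker(\rho-\beta)|\le|\ker\beta|\,|M|.$$

Let $\operatorname{End}_\Gamma A=\mathbb F_q$. The $p'$-group $Z=\mathbb F_q^\times$ acts on $\mathcal E$ by pullback. Precomposition on $W$ makes $\mathcal H$ an $\mathbb F_q$-space, and $\rho$ is equivariant for this *scalar* action. The map $\beta$ is equivariant for the *diagonal* action $b(x,y)\mapsto b(\lambda x,\lambda y)$.

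Put $\mathcal Q=\beta(\mathcal E)$. By Maschke's theorem there is a $Z$-equivariant section $\mathcal Q\to\mathcal E/p\mathcal E$. Let $\Theta:\mathcal Q\to\mathcal H$ be its composite with $\rho$. The image of $\rho-\beta$ contains $(\Theta-1)\mathcal Q$, so it suffices to show that $\Theta$ has at most $|M|$ fixed vectors.

Decompose $\mathcal B=\mathcal B_0\oplus\mathcal B_1$ under the diagonal action, where $\mathcal B_0$ is the isotypic component of the natural $\mathbb F_pZ$-module $\mathbb F_q$. Write $\mathcal Q=\mathcal Q_0\oplus\mathcal Q_1$ correspondingly. Since $\mathcal H$ is a sum of natural modules, $\Theta(\mathcal Q_1)=0$. If $p$ is odd, then $-1$ acts trivially in the diagonal action. So $\mathcal B_0=0$ and $\Theta=0$, and we are done.

Let $p=2$. For $b\in\mathcal B_0$ the function $\lambda\mapsto b(\lambda x,\lambda y)$ is additive, so $b(\lambda x,y)=b(x,\lambda y)$. The diagonal action of $\lambda$ on $\mathcal B_0$ is therefore the scalar $\lambda^2$. The two actions commute, so $\mathcal B_0$ and $\mathcal B_1$ are $\mathbb F_q$-subspaces of $\mathcal H$. Compose $\Theta$ with an $\mathbb F_q$-linear projection $\mathcal H\to\mathcal B_0$ that kills $\mathcal B_1$. This gives $\Theta_0:\mathcal Q_0\to\mathcal B_0$ with
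$$\Theta_0(\lambda^2b)=\lambda\Theta_0(b).$$

If $b=b_0+b_1$ is fixed by $\Theta$, then $b=\Theta b_0$ and $b_0$ is fixed by $\Theta_0$. Fixed vectors of $\Theta_0$ that are independent over $\mathbb F_2$ are independent over $\mathbb F_q$. To see this, take a shortest relation with one coefficient equal to 1, apply $\Theta_0$, and subtract. So the fixed space has $\mathbb F_2$-dimension at most
$$\dim_{\mathbb F_q}\operatorname{Hom}_\Gamma(A,W)\le\dim W/\dim A=\dim M.\qquad∎$$

## 5. Proof of Theorem D

Fix $0<\eta<1/2$. Constants in $O(\cdot)$ depend only on $\Gamma$ and $\Delta$. The letter $C$ and the word "bounded" refer to constants that may also depend on $\eta$ and on the family $\mathcal D$ below, but not on $N$ or $n$. We set $\langle A,B\rangle_\Lambda=0$ if $A$ is nonabelian or has a different characteristic from $B$.

By (F1), choose $k_0\ge2^{1/\eta}$ such that $|H_2(T,\mathbb Z)|\le|T^r|^\eta$ whenever $T$ is nonabelian simple and $|T^r|>k_0$. Call a group *small* if its order is at most $k_0$, and *large* otherwise.

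For a simple module $M$, put $M^+=M\otimes\mathbb F_p[\Gamma/\Delta]$. Then $M\subseteq M^+$, and Shapiro's lemma gives $\langle A,M^+\rangle=\langle A,M\rangle_\Delta$. Call $M$ *exceptional* if $\operatorname{Hom}_\Gamma(A\oplus(A\otimes A),M^+)\neq0$ for some small simple module $A$. There are finitely many exceptional modules.

Let $\mathcal D$ be a finite family of $\Gamma$-modules containing $M$ and $M^+$ for every exceptional $M$. We allow further members $D$, provided that $D$ is $p$-primary for some $p$, $D[p]$ is finite, and $\Gamma$ acts through a finite quotient.

Choose a normal subgroup $F\le\Delta$ of finite index in $\Gamma$ that acts trivially on all members of $\mathcal D$ and lies in the kernel of every action of $\Gamma$ on a small group. Nonabelian chief factors inside $F$ are then large.

**Proposition 2.** *Let $N\le F$ be normal of index at most $2^n$ in $\Gamma$. There exist*

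- *a series $F\ge K_0>\dots>K_s=N$ with $\Gamma$-chief factors $A_j=K_{j-1}/K_j$,*
- *a set $Y\subseteq N$ of bounded size, and*
- *for each $D\in\mathcal D$, a $p$-primary $\Gamma/N$-module $\hat D\supseteq D$ with $\hat D[p]=D[p]$,*

*with the following properties.*

*(a) $|\operatorname{Hom}_\Gamma(K,B)|\le|B|^C$ for every normal $K\ge K_0$, every prime $p$ and every finite $\mathbb F_p\Gamma$-module $B$.*

*(b) Put $M=D[p]$ and $\ell_j(D)=\log|\{\varphi\in\operatorname{Hom}_\Gamma(K_j,\hat D):\varphi(Y)=0\}|$. Then*
$$\ell_0(D)\le\eta n\log|M|,\qquad \ell_j(D)-\ell_{j-1}(D)\le\langle A_j,M\rangle+2\eta\log|A_j|\log|M|.$$
*If $A_j$ is a small $p$-group, then $E_\varphi\in H^1(\Gamma,\operatorname{Hom}(A_j,M))$ for all $\varphi\in\operatorname{Hom}_\Gamma(K_j,\hat D)$.*

*(c) If $A_j$ is abelian and $\Lambda\in\{\Gamma,\Delta\}$, then*
$$\log|\operatorname{Hom}_\Gamma(K_{j-1},A_j)|\le\sum_{i<j}\langle A_i,A_j\rangle_\Lambda+(O(\eta n)+C)\log|A_j|.$$

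*Proof.* **Choice of $\hat D$.** Apply Zorn's lemma inside a divisible hull of $D$, and take $\hat D$ maximal with the stated properties. Consider an extension $0\to\hat D\to E\to A\to0$ of $\Gamma/N$-modules, with $A$ simple of characteristic $p$. Maximality gives $E[p]\ne\hat D[p]$, so $E[p]$ maps onto $A$. Thus *every such extension splits as abelian groups*.

**Choice of $K_0$.** For a normal subgroup $K$ of finite index, inflation–restriction gives
$$|\operatorname{Hom}_\Gamma(K,B)|\le|H^1(\Gamma,B^K)|\,|H^2(\Gamma/K,B^K)|.\tag{1}$$
Call $K$ *thin* if $\Gamma/K$ has bounded rank and its order has bounded prime divisors. For thin $K$, restriction to a Sylow subgroup and (F2) bound the right side of (1) by $|B|^C$.

Let $J_0$ be the subgroup of $F$ that acts trivially on every $\hat D$. It contains $N$, and it is thin by (F2). Consider the boundedly many modules $\hat D$ and $\operatorname{Hom}(A,D[p])$, for $D\in\mathcal D$ and $A$ small and simple. Let $J_{l+1}/N$ be the common kernel of all $\Gamma$-homomorphisms from $J_l/N$ to these modules.

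Suppose $J_l$ is thin. For each of these modules $E$, the group $\operatorname{Hom}_\Gamma(J_l,E)[p]=\operatorname{Hom}_\Gamma(J_l,E[p])$ has bounded order. So $\operatorname{Hom}_\Gamma(J_l/N,E)$ has boundedly many generators, and $J_l/J_{l+1}$ is abelian of bounded rank.

It follows that $J_l$ is thin for all $l\le\lceil1/\eta\rceil$. For some such $l\ge1$ we have $|J_l:J_{l+1}|\le2^{\eta n}$. Put $K_0=J_l$, and take any chief series from $K_0$ to $N$. Then (a) holds, and
$$|\operatorname{Hom}_\Gamma(K_0/N,\hat D)|\le2^{\eta n\dim M}.\tag{2}$$

**Choice of $Y$.** By (a), the Pontryagin dual of $\operatorname{Hom}_\Gamma(K_0,\hat D)$ is a $\mathbb Z_p$-module with boundedly many generators. Consider the characters $\varphi\mapsto\chi(\varphi(y))$, where $y\in N$ and $\chi$ is a character of $\hat D$. By Nakayama's lemma, the submodule they generate is generated by boundedly many of them.

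Let $Y$ consist of the elements $y$ that occur, for all $D\in\mathcal D$. A map in $\operatorname{Hom}_\Gamma(K_0,\hat D)$ that kills $Y$ then kills $N$. So (2) gives the bound on $\ell_0(D)$.

**Proof of (b).** Since $Y\subseteq K_j$, requiring maps to vanish on $Y$ leaves the kernel of restriction unchanged and does not enlarge its cokernel. Lemma 1 and the choice of $k_0$ therefore give the required inequality unless $A_j$ is a small $p$-group.

In that case $J_0$ acts trivially on $A_j$ and $\hat D$. So it acts on $E_\varphi$ through a $\Gamma$-homomorphism $J_0\to\operatorname{Hom}(A_j,M)$, which kills $N$. Hence $J_1$ acts trivially on $E_\varphi$. Since $K_{j-1}\le J_1$ acts by conjugation, $E_\varphi$ is abelian. It is a $\Gamma/N$-module, so it splits as an abelian group. Thus $E_\varphi\in H^1$, and the inequality holds with no error term.

**Proof of (c).** Put $M=A_j$. Let $B=M$ if $\Lambda=\Gamma$, and $B=M^+$ otherwise. It suffices to bound $\log|\operatorname{Hom}_\Gamma(K_{j-1},B)|$. If $M$ is exceptional, this is at most $\ell_{j-1}(B)+|Y|\log|B|$, and (b) applies.

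Suppose $M$ is not exceptional. Let $i_0\le j-1$ be least such that $K_{i_0}$ acts trivially on $M$, and hence on $B$. We claim that $|\operatorname{Hom}_\Gamma(K_{i_0},B)|\le|B|^C$. For $i_0=0$ this is (a). Otherwise, by Clifford's theorem, $B$ is a semisimple $A_{i_0}$-module with no trivial summand. There are two cases.

- If $A_{i_0}$ is abelian, then it is a $p'$-group and $H^*(A_{i_0},B)=0$.
- If $A_{i_0}=T^r$, then $H^0(A_{i_0},B)=0$. The Künneth formula over $\overline{\mathbb F}_p$ and (F1) give $\dim H^1(A_{i_0},B)\le2\dim B$ and $\dim H^2(A_{i_0},B)\le18\dim B$.

In both cases the Hochschild–Serre spectral sequence gives $\dim H^2(\Gamma/K_{i_0},B)=O(\dim B)$. The claim follows from (1).

Now pass through the factors $A_i$ with $i_0<i<j$, using coefficients $B$. If $A_i$ is a small $p$-group, the commutator and power maps of $E_\varphi$ vanish because $M$ is not exceptional. So $\log|\operatorname{Hom}_\Gamma(-,B)|$ increases by at most $\langle A_i,B\rangle$. For all other factors, Lemma 1 gives the same bound with error $2\eta\log|A_i|\log|B|$.

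Finally, the omitted terms with $i\le i_0$ satisfy $\langle A_i,B\rangle\ge-\log|\operatorname{Hom}_\Gamma(A_i,B)|$. This lower bound is $0$ for small $A_i$, and is at least $-\log|B|$ for each of the at most $\eta n$ large factors. ∎

**The count.** We generate a random normal subgroup. Start with $K=\Gamma$. At each step choose an integer $k\ge1$, each with probability at least $1/(2k^2)$.

- If $k=1$, output $K$.
- If $k$ is a prime power, choose uniformly an isomorphism type of simple $\Gamma/K$-module $A$ of order $k$. Then choose $\pi\in\operatorname{Hom}_\Gamma(K,A)$ uniformly, and replace $K$ by $\ker\pi$.
- Otherwise, replace $K$ by a uniformly chosen $K'$ such that $K/K'$ is a nonabelian chief factor of order $k$.

The process aborts if a choice is impossible.

Take $N$ as in Proposition 2, and extend its series to a chief series starting at $\Gamma$. We bound the *cost* of this series, that is, minus the logarithm of the probability that the process follows it and outputs $N$.

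The integers $k$ cost $O(n)$. A small module has boundedly many possible types. A large module has at most $|\Gamma:K|\le2^n$ possible types, and at most $\eta n$ large factors occur. So the modules cost at most $\eta n^2+Cn$.

In a nonabelian step, $K'$ is determined by a homomorphism $\Gamma\to\operatorname{Aut}(T^r)$. By (F1) there are at most $2\log k$ possible groups $T^r$, and $|\operatorname{Aut}(T^r)|\le k^2r!\le k^{2+\log n}$. These steps cost $O(n\log n)$ in total.

The maps $\pi$ above $K_0$ cost at most $Cn$, by (a). The total cost is therefore at most
$$\sum_{A_j\text{ abelian}}\log|\operatorname{Hom}_\Gamma(K_{j-1},A_j)|+O(\eta n^2+n\log n)+Cn.\tag{3}$$

Now let $N'$ be normal of index $m$. Put $N=N'\cap F$ and $2^n=m|\Gamma:F|$. Then $|K_0:N|$ divides $m$. Apply (c), choosing the better $\Lambda$ for each prime. This shows that $N$ is output with probability at least
$$2^{-\sum_pb_p(v_p)-O(\eta n^2+n\log n)-Cn}.$$
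The probabilities of distinct outputs sum to at most 1. Applying (F5) and letting $\eta\to0$ proves Theorem D. ∎

## 6. Proof of Theorem B

Let $\Gamma=\Delta$ be free of rank $d$. Each $d$-generator group of order $m$ arises from between $1$ and $m^d$ normal subgroups, so the two counts agree within the error term. Here $\langle A,B\rangle=(d-1)\dim A\dim B\log p$. Thus $b_p(v)\le\frac{d-1}2v^2\log p$, and Theorem D gives the upper bound.

For fixed $p$, Theorem C with $Q=1$ gives $p^{(d-1)v^2/2-o(v^2)}$ normal subgroups of index $p^{v'}$, where $0\le v-v'=o(v)$. Each contains a normal subgroup of index exactly $p^v$. A group of order $p^v$ has at most $p^{o(v^2)}$ subgroups of order $p^{o(v)}$. So $f_d(p^v)\ge p^{(d-1)v^2/2-o(v^2)}$.

For general $m$, take direct products of these groups for $p\le p_0$ and of cyclic groups for $p>p_0$. The omitted terms satisfy $\sum_{p>p_0}v_p^2\log p\le\log^2m/\log p_0$, and we let $p_0\to\infty$. Finally, $\sum v_p^2\log p\le\log^2m$, with equality for powers of 2. This gives the statements about $X$. ∎

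## 7. The modular group

For an involution $t$ acting on an $\mathbb F_2$-space $W$, let $\tau(W)=2\dim W^t-\dim W$. This is the number of trivial Jordan blocks. We have
$$\dim Z^1(\langle t\rangle,W)=\tfrac12(\dim W+\tau(W)),\qquad\tau(\operatorname{Hom}(A,B))=\tau(A)\tau(B).$$

We also use the following remark, valid for any $\Gamma$. Suppose $\langle A,B\rangle_\Lambda\le f(A,B)$, where $f$ is symmetric and additive over direct sums. For simple $A$, Frobenius reciprocity gives $f(A,A)\ge-\log|\operatorname{End}_\Lambda A|\ge-|\Gamma:\Lambda|\log|A|$. So, for $V=\bigoplus A_i$ with each $A_i$ simple,
$$\sum_{i<j}\langle A_i,A_j\rangle_\Lambda\le\tfrac12f(V,V)+O(\log|V|).\tag{4}$$

**Proposition 3.** *For $\Gamma=\Delta=\langle t,a\mid t^2,a^3\rangle$, Theorem D holds with $b_2(v)$ replaced by $\frac2{15}v^2$.*

*Proof.* In characteristic 2,
$$\langle A,B\rangle=\tfrac12\big(\dim A\dim B+\tau(A)\tau(B)\big)-\dim\operatorname{Hom}_{\langle a\rangle}(A,B).\tag{5}$$
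Call an $\mathbb F_2\Gamma$-module *flat* if $t$ acts trivially. The simple flat modules are $\mathbb F_2$ and $\mathbb F_4=\mathbb F_2(\omega)$, where $a$ acts as $\omega$. We show that the cost of a series can be lowered by about $x^2/4$, where $x$ is the total dimension of its flat factors.

**The modified process.** For flat $M$, let $D_M$ be the divisible module with $D_M[2]=M$ and trivial $t$-action. It is a sum of copies of $\mathbb Q_2/\mathbb Z_2$ and $\mathbb Z[\omega]\otimes\mathbb Q_2/\mathbb Z_2$. For flat $A$ and an $\mathbb F_2$-linear map $u:A\to M$, let $B_u=A\oplus D_M$, with $a$ acting diagonally and $t(y,z)=(y,z+uy)$.

Include in $\mathcal D$ all $D_M$ and $B_u$ with $\dim A,\dim M\le2$. By divisibility, $\hat D_M=D_M$.

For a subspace $S\subseteq\operatorname{Hom}(A,M)$, let $U_S$ be the space of those $\pi\in\operatorname{Hom}_\Gamma(K,A)$ that lift to $\operatorname{Hom}_\Gamma(K,B_u)$ for every $u\in S$. A lift amounts to an $a$-equivariant homomorphism $\psi:K\to D_M$ with $\psi(tkt^{-1})=\psi(k)+u\pi(k)$. So lifts can be added.

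At a flat step, the process now first chooses one of the boundedly many pairs $(M,S)$ with $M$ simple and flat. It then chooses $\pi$ uniformly from $U_S$. The extra choices cost $O(n)$.

Fix $N$ and the data of Proposition 2. Let $U_S^Y$ be defined in the same way, using lifts that vanish on $Y$. Since $|Y|$ is bounded and $B_u$ has rank at most 4, we have $\dim U_S\le\dim U_S^Y+C$.

**Deficits.** Let $x_j$ be the total dimension of the flat factors among $A_1,\dots,A_j$. Put
$$e_j(B)=\sum_{i\le j}\langle A_i,B\rangle,\qquad\xi_j=\eta n+2\eta\log|K_0:K_j|\le3\eta n.$$
For $M\in\{\mathbb F_2,\mathbb F_4\}$, define $\delta_j(M)$ by
$$\ell_j(D_M)=e_j(M)+(\xi_j-\delta_j(M))\dim M.$$
By Proposition 2(b), $\delta_j(M)$ is nonnegative and nondecreasing in $j$. Put $\delta_j=\min_M\delta_j(M)$.

Suppose that $A=A_j$ is flat, and put $W=\operatorname{Hom}(A,M)$. The map $u\mapsto B_u$ identifies $W$ with $H^1(\Gamma,W)$. By (b), the extensions $E_\varphi$ with $\varphi\in\operatorname{Hom}_\Gamma(K_j,D_M)$ and $\varphi(Y)=0$ form an $\operatorname{End}_\Gamma(M)$-subspace $S\subseteq W$. The projection $K_{j-1}\to A$ lies in $U_S^Y$. With $\theta=\dim S/\dim W\in\{0,\frac12,1\}$, we have exactly
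$$\delta_j(M)-\delta_{j-1}(M)=(1-\theta+2\eta)\dim A.\tag{6}$$

**The cost of a flat step.** Choose $M$ with $\delta_j(M)=\delta_j$, and take the corresponding $S$ and $\theta$. In this part we omit the subscript $j-1$. By (6), applied to both flat simple modules, $\delta(M)=\delta+O(1)$. Since $A\subseteq D_A$,
$$\dim U_0^Y\le e(A)+(\xi-\delta)\dim A.\tag{7}$$

Next let $S'\ne0$ be a subspace of $W$ stable under both $\operatorname{End}_\Gamma M$ and $\operatorname{End}_\Gamma A$. Let $A'$ and $M'$ be the direct powers of $A$ and $M$ of dimension 2. There is a linear isomorphism $u:A'\to M'$ with all components in $S'$. Indeed, either $S'=W$, or $A=M=\mathbb F_4$ and $S'$ contains the identity or the Frobenius map.

The involution $t$ acts freely on $B_u[2]$, whereas $\tau(A'\oplus M')=4$. So (5) gives
$$e(B_u[2])\le e(A')+e(M')-2x.$$
Every map $K\to A'$ with components in $U^Y_{S'}$ has a lift to $B_u$ vanishing on $Y$. The space of maps with such a lift has dimension at most
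$$\ell(B_u)-\ell(D_{M'})\le e(A')+2(\xi-x+\delta(M)).$$
Therefore
$$\dim U^Y_{S'}\le e(A)+(\xi-x+\delta+O(1))\dim A.\tag{8}$$

If $\theta=1$, then (8) applies to $S$ itself. If $\theta=\frac12$, then $A=\mathbb F_4$, and we take $S'=S+S\omega$. In that case $U^Y_{S'}=U^Y_S\cap\omega^{-1}U^Y_S$, so $2\dim U^Y_S\le\dim U^Y_0+\dim U^Y_{S'}$. In all cases, (7) and (8) give
$$\dim U_S\le e(A)+(\xi-\sigma_j)\dim A+C,\qquad\sigma_j=\max\{\delta,\ (1-\theta)\delta+\theta(x-\delta)\}.$$

**Summing the savings.** Put $\gamma_j=\max\{x_j/2-\delta_j,0\}$. At a flat step,
$$\sigma_j\ge x_{j-1}/2+(2\theta-1)\gamma_{j-1}.$$
By (6), we also have $\gamma_j\le\max\{\gamma_{j-1}+(\theta-\frac12)\dim A_j,\,0\}$. Hence
$$\sigma_j\dim A_j\ge\tfrac14(x_j^2-x_{j-1}^2)+\gamma_j^2-\gamma_{j-1}^2-O(1).$$
At other steps $\gamma_j$ does not increase, and $\gamma_0=0$. The savings therefore total at least $x_s^2/4-O(n)$.

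**The remaining form.** Let $V$ be the direct sum of the $A_j$ of characteristic 2. Write $\dim V=v=x+y$, with $x=x_s$.

If $A$ is simple and not flat, then the $t$-fixed space of $A\otimes\mathbb F_4$ meets every eigenspace of $a$ trivially. Otherwise the normal closure of $t$ would fix a nonzero vector of $A$, and hence all of $A$. So $\dim A^t\le\frac23\dim A$, that is, $\tau(A)\le\frac13\dim A$. Thus $\tau(V)\le x+y/3$. Also $\dim\operatorname{End}_{\langle a\rangle}V\ge v^2/3$.

Use Proposition 2(c) at the steps that are not flat. By (4) and (5), the maps $\pi$ in characteristic 2 cost, up to $O(\eta n^2)+Cn$, at most
$$\frac{v^2}{12}+\frac{(x+y/3)^2-x^2}{4}=\frac{v^2}{12}+\frac{vy}{6}-\frac{5y^2}{36}\le\frac{v^2}{12}+\frac{v^2}{20}=\frac{2v^2}{15}.$$
The rest of the count in Section 5 is unchanged. ∎

## 8. Proof of Theorem A

### Lower bounds

The group $\Gamma=C_3*C_3$ acts edge-transitively on the cubic tree. Map both factors isomorphically onto $Q=C_3$. The kernel $F$ is free of rank 2, and $H_1(F,\mathbb F_2)$ is the cycle space of three parallel edges permuted by $Q$. This is the 2-dimensional simple module, and its tensor square contains $\mathbb F_2Q$. Theorem C gives $2^{(1/6-o(1))n^2}$ normal subgroups $N$ with $|F:N|\le2^n$.

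The quotient of the tree by $N$ is cubic and edge-transitive, with at most $2^{n+1}$ vertices. It is simple for large $n$, because $N\le Z_i$ with $i\to\infty$. The subgroup $N$ is the kernel of the action of the 2-generator group $\Gamma$ on this graph. So, by (F4), a graph with at most $X$ vertices arises from at most $(384X)^2$ subgroups. Hence
$$\mathrm{AT}(X)+\mathrm{SS}(X)\ge X^{(1/6-o(1))\log X}.\tag{9}$$

The same argument applies to the arc-transitive group $C_2*C_3$, with $Q=S_3$. Here $F$ is the level 2 congruence subgroup, of rank 2. The module $H_1(F,\mathbb F_2)$ is the 2-dimensional simple module, and its tensor cube contains $\mathbb F_2S_3$. This gives the lower bound for $\mathrm{AT}(X)$.

### The upper bound for arc-transitive graphs

By (F4) and (F5), it suffices to count normal subgroups of index $O(X)$ in the groups $\Gamma$ with $s=1,2,4$.

**Odd primes.** In each case $\Gamma$ is generated by an involution $c$ and a subgroup $H$ that is cyclic or a 2-group. For odd $p$ we have $\dim Z^1(H,W)\le\dim W$. Hence $\langle A,B\rangle\le\log|W^-|$, where $W^-$ is the $(-1)$-eigenspace of $c$ on $W=\operatorname{Hom}(A,B)$. On $\operatorname{End}V$ this eigenspace has at most half the dimension. By (4),
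$$b_p(v)\le\frac{(v\log p)^2}{4\log3}+O(v\log p),\qquad\frac1{4\log3}<0.158.$$

**The prime 2.** For $s=1$, Proposition 3 gives the constant $2/15$.

For $s=2,4$, choose $S_3=\langle a,c\rangle$ in a vertex stabiliser, with $a$ of order 3 and $c$ an involution. For an $\mathbb F_2\Gamma$-module $W$, write $w=\dim W$ and $\alpha=\dim W^a$, and let $\tau$ refer to $c$. The $S_3$-module $[W,a]$ is a sum of 2-dimensional simple modules, on which $c$ acts freely. Hence $\tau\le\alpha$.

In particular, let $\dim V=v$ and $\dim V^a=\lambda v$. Then $W=\operatorname{End}V$ satisfies
$$w=v^2,\qquad\alpha=\big(\lambda^2+\tfrac12(1-\lambda)^2\big)v^2,\qquad\tau\le\lambda^2v^2.\tag{10}$$

Recall also that if $H'$ has odd index in a finite group $H$, then the cocycles on $H$ that vanish on $H'$ are coboundaries. They form a space of dimension $\dim W^{H'}-\dim W^H$.

*Case $s=2$.* Take the index 2 subgroup $\Delta=S_3*_{\langle c\rangle}S_3$. Its two factors are conjugate in $\Gamma$, and $\dim W^c-\dim W^{S_3}=(w-\alpha)/2$. So, for $W=\operatorname{Hom}(A,B)$,
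$$\langle A,B\rangle_\Delta\le\tfrac12(w+\tau)+(w-\alpha)-w.$$
By (10), the right side is at most $\lambda(1-\lambda)v^2\le v^2/4$ on $\operatorname{End}V$. Thus (4) gives $b_2(v)\le v^2/8+O(v)$.

*Case $s=4$.* Here $\Gamma=S_4*_{D_8}E$. Let $r\in E$ have order 8, and put $z=r^4$, the central involution of $D_8$. Let $V_1$ be the normal four-group of $S_4$. Since $\Gamma$ acts faithfully on the tree, $V_2=V_1^r$ is the other four-group of $D_8$. It follows that $z$ is conjugate in $\Gamma$ to the transposition $c$, so $\tau$ may be computed using $z$.

A cocycle on $E$ that vanishes on $\langle r\rangle$ is determined by a single element of $W^r$. Hence
$$\dim Z^1(E,W)\le\dim Z^1(\langle r\rangle,W)+\dim W^r=w+\nu,$$
where $\nu$ counts the Jordan blocks of $r$ of size less than 8. Each such block has a trivial summand for $z$, so $\nu\le\tau$.

The cocycles on $S_4$ that vanish on $D_8$ form a space of dimension $\kappa=\dim W^{D_8}-\dim W^{S_4}$. Viewing $W^{V_1}$ as an $S_3$-module gives $\dim[W^{V_1},a]=2\kappa$, and so
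$$\dim W^{V_2}=\dim W^{V_1}\ge\dim W^{S_4}+2\kappa=\dim W^{D_8}+\kappa.$$
The spaces $W^{V_1}$ and $W^{V_2}$ lie in $W^z$ and intersect in $W^{D_8}$. Therefore
$$\tfrac12(w+\tau)=\dim W^z\ge\dim W^{D_8}+2\kappa\ge3\kappa.$$
Combining the two estimates,
$$\langle A,B\rangle_\Gamma\le\tau+\kappa\le(w+7\tau)/6.$$

The subgroup $\Delta=\langle a,a^r\rangle$ is edge-transitive, so it has finite index. It satisfies
$$\langle A,B\rangle_\Delta\le w-2\alpha.$$
By (4) and (10),
$$b_2(v)\le\frac{v^2}{2}\max_{0\le\lambda\le1}\min\Big\{\frac{1+7\lambda^2}{6},\ 2\lambda-3\lambda^2\Big\}+O(v).$$
The first expression is less than $0.329$ for $\lambda\le0.373$. The second is less than $0.329$ for $\lambda\ge0.373$. Hence $b_2(v)\le0.1645v^2+O(v)$.

In every case, the prime $p$ contributes at most $0.1645(v_p\log p)^2+O(v_p\log p)$. Theorem D and Proposition 3 now give
$$\mathrm{AT}(X)\le X^{(0.1645+o(1))\log X}.$$
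Since $0.165<1/6$, the lower bound for $\mathrm{SS}(X)$ follows from (9).

### The upper bound for semisymmetric graphs

In each group of (F4), two elements of order 3 fixing adjacent vertices generate an edge-transitive subgroup, which has finite index. By (F5), it suffices to apply Theorem D to $C_3*C_3=\langle a\rangle*\langle b\rangle$.

For $p\ne3$ we have $\langle A,B\rangle=(\dim W-\dim W^a-\dim W^b)\log p$. So (4) gives $b_p(v)\le\frac16v^2\log p+O(v\log p)$. For $p=3$, generation by two elements gives $b_3(v)\le\frac12v^2\log3$. Since $1/(2\log3)<0.316$, this completes the proof. ∎
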